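\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sL}{\mathsf{L}}
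\newcommand{\sR}{\mathsf{R}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\title[On Brou\'e's Conjecture for Finite Classical Groups]{On Brou\'e's Conjecture for Finite Classical Groups at All Non-Defining Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
M. Livesey proved Brou\'e's Abelian Defect Group Conjecture for the unipotent Rouquier blocks of the finite classical groups at linear primes. Categorical actions have since carried his result to many other blocks, again at linear primes. We prove the conjecture, in its splendid form, for all blocks of these groups, for every prime power $q$ and every prime not dividing $q$. We also prove it for all simply connected finite groups of Lie type at all good non-defining primes. The main tool is a Mackey formula for the cohomology complexes of certain Deligne--Lusztig varieties.
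\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Notation}

Fix a prime $p$. Let $\cO$ be the ring of integers of a finite extension of $\mathbb{Q}_p$ that is large enough for all the finite groups we meet, and let $k$ be its residue field. Our subject is the following conjecture of M. Brou\'e \cite{Br90}, in the stronger form due to J. Rickard \cite{Ri96}.

\begin{con}[Brou\'e]\label{con}
A block of a finite group $G$ over $\cO$ with abelian defect group $D$ is splendidly Rickard equivalent, and so derived equivalent, to its Brauer correspondent in $N_G(D)$.
\end{con}

For $GL_n(q)$ with $p\nmid q$ the derived equivalence was obtained by J. Chuang and R. Rouquier \cite{CR}, building on work of H. Miyachi and W. Turner. For the other classical groups the same plan has been followed at linear primes.

\begin{enumerate}
\item M. Livesey \cite{Li} found, for each weight $w<p$, a unipotent block that is Morita equivalent to the principal block of a group built from $GL_d(q).2\wr S_w$, and deduced the conjecture for that block. Here $q$ is odd unless the group is unitary.
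\item O. Dudas, M. Varagnolo and E. Vasserot \cite{DVV1,DVV2} deduced the derived equivalence for all unipotent blocks of the unitary groups and of the groups of types $B$ and $C$.
\item P. Li, Y. Liu and J. Zhang \cite{LLZ} treated all blocks of $SO_{2n+1}(q)$ with $q$ odd. The corresponding result for $Sp_{2n}(q)$ and $O^\pm_{2n}(q)$ is announced in \cite{LSZ}.
\end{enumerate}

We remove the restrictions on the prime, on the block and on $q$. Let $\bG$ be a connected reductive group over the algebraic closure of a finite field of characteristic different from $p$. Let $F$ be an endomorphism of $\bG$, some power of which is a Frobenius endomorphism. We write $G=\bG^F$, and similarly for other $F$-stable groups. Recall that the bad primes are $2$ in types $B$, $C$, $D$, the primes $2,3$ in types $G_2$, $F_4$, $E_6$, $E_7$, and $2,3,5$ in type $E_8$. With $\bG^*$ the dual group, consider the condition
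\begin{equation}\tag{H}
p\text{ is good for }\bG\text{ and divides neither }|Z(\bG)/Z(\bG)^\circ|\text{ nor }|Z(\bG^*)/Z(\bG^*)^\circ|.
\end{equation}

\begin{thm}\label{thm:intro}
(cf. Theorem \ref{thm:main}, Lemma \ref{lem:H}, Lemma \ref{lem:SL})
Conjecture \ref{con} holds for all blocks of $\cO G$ with abelian defect groups in each of the following cases:
\begin{enumerate}
\item condition (H) holds;
\item $\bG$ is semisimple and simply connected and $p$ is good for $\bG$.
\end{enumerate}
\end{thm}

In case (1) the centraliser of a defect group in $\bG$ is a Levi subgroup, and the equivalence is given over $k$ by the cohomology complex of a Deligne--Lusztig variety attached to it, as Brou\'e predicted.

\begin{cor}\label{cor:intro}
Let $q$ be any prime power and let $G$ be one of $GL_n(q)$, $SL_n(q)$, $U_n(q)$, $SU_n(q)$, $Sp_{2n}(q)$, $CSp_{2n}(q)$, $SO_{2n+1}(q)$, $SO^\pm_{2n}(q)$, $CSO^\pm_{2n}(q)$, $Spin_{2n+1}(q)$ or $Spin^\pm_{2n}(q)$. Then Conjecture \ref{con} holds for all blocks of $\cO G$ with abelian defect groups, for every prime $p\nmid q$.
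\end{cor}

Here $U_n(q)\leq GL_n(q^2)$, and the orthogonal groups are the fixed points of the connected algebraic groups, also when $q$ is even. We use neither Rouquier blocks nor categorical actions. The proof of Theorem \ref{thm:intro} has three steps.

\begin{enumerate}
\item For suitable parabolic subgroups, Deligne--Lusztig induction of cuspidal complexes satisfies a Mackey formula in which cohomology is counted without signs (Theorem \ref{thm:mackey}).
\item A condition on the defect group of a block forces all its perfect complexes to be cuspidal (Proposition \ref{prop:cusp}).
\item The resulting dimension count is enough to produce a splendid Rickard equivalence (Proposition \ref{prop:crit}).
\end{enumerate}

The varieties we use are those proposed by M. Brou\'e and J. Michel \cite{BM} and by F. Digne and J. Michel \cite{DM}. We describe them through eigenvectors, in the manner of X. He and S. Nie \cite{HN}. Earlier cases of this geometric approach include $p\mid q-1$, due to L. Puig \cite{Pu}, and the Coxeter case, see \cite{DR}.

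The closest work is that of A. Eteve \cite{Et}. He proves, with modular and integral coefficients, that the cohomology complex has no self-extensions of non-zero degree for a suitable root of the full twist, and also for suitable non-extendable periodic elements in the parabolic case. He leaves the application to Conjecture \ref{con} to later work. When the Levi subgroup is a torus, our Proposition \ref{prop:bound} is a numerical form of his reduction to the Hecke category, and the inequality behind step (1) is essentially his result. We need arbitrary $d$-split Levi subgroups. For these the Mackey formula has additional terms, and Proposition \ref{prop:paths} and step (2) are what dispose of them. Step (3) adapts arguments of E. Dade \cite{Da}, J. Rickard \cite{Ri96} and R. Rouquier \cite{Ro01}.

Section 2 contains the combinatorics and section 3 the block theory. In section 4 we introduce the Levi subgroups and varieties. Section 5 bounds the morphisms between their cohomology complexes, and section 6 carries out steps (1) and (2). Theorem \ref{thm:intro} is proved in section 7 and Corollary \ref{cor:intro} in section 8.

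\section{Some Combinatorics of Weyl Groups}\label{sec:comb}

Let $W$ be a finite reflection group on a Euclidean space $E$, with simple reflections $S$, fundamental chamber $\fc$ and roots $\Phi\supseteq\Phi^+$. In this section roots are linear forms of length $1$. For $I\subseteq S$ we have the parabolic subgroup $W_I$, its longest element $w_I$, its roots $\Phi_I$, and the set $W^I=\{x\in W\mid x\Phi_I^+\subseteq\Phi^+\}$ of minimal coset representatives.

Fix $I$, an isometry $\phi$ of $E$ stabilising $\Phi^+$, an element $v\in W$, an angle $\theta\in[0,\pi]$ and a vector $\lambda\in E\otimes\mathbb{C}$ such that:
\begin{enumerate}
\item[(i)] $\sigma=v\phi$ stabilises $\Phi_I^+$ and $\sigma\lambda=e^{i\theta}\lambda$;
\item[(ii)] $\alpha(\lambda)=0$ for $\alpha\in\Phi_I$, and $\re\alpha(\lambda)>0$ for $\alpha\in\Phi^+\setminus\Phi_I$.
\end{enumerate}
Set $\Omega=\{x\in W\mid x\Phi_I^+=\Phi_I^+,\ x\sigma=\sigma x\}$.

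Let $s\in S$ and $u\in W$. A \emph{left $s$-move} either replaces $u$ by $su$ or, provided that $su>u$, leaves $u$ unchanged. A \emph{right $s$-move} either replaces $u$ by $us$ or, provided that $us<u$, leaves $u$ unchanged. A move leaving $u$ unchanged is a \emph{fold}. Paths made of such moves are a two-sided version of the distinguished subexpressions of V. Deodhar \cite{De}.

\begin{prop}\label{prop:paths}
There is a reduced expression $v=s_1\cdots s_m$, and a shuffle $\Sigma$ of the sequence of left $s_1,\dots,s_m$-moves with the sequence of right $s_1,\dots,s_m$-moves, with the following property. Let $x\in W^I$ and $y,z\in W_I$, and let $z=r_1\cdots r_l$ be reduced. Suppose we are given a path from $xyw_I$ to $\phi xw_I\phi^{-1}$ consisting of left $r_1,\dots,r_l$-moves followed by the moves of $\Sigma$. Put $\kappa=x^{-1}\lambda$.
\begin{enumerate}
\item We have $y\sigma\kappa=e^{i\theta}\kappa$.
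\item If $\Phi_I$ vanishes on $\kappa$, then $x\in\Omega$, $y=x^{-1}zx$ and the path has no folds.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The shuffle.} Put $\lambda(t)=\re(e^{it}\lambda)$, so that $\sigma\lambda(t)=\lambda(t+\theta)$. Call $t$ regular if the only roots vanishing at $\lambda(t)$ are those of $\Phi_I$. For regular $t$ let $\fc(t)$ be the chamber on which $\Phi_I^+$ is positive and whose closure contains $\lambda(t)$. Then $0$ and $\theta$ are regular, $\fc(0)=\fc$ and $\fc(\theta)=\sigma\fc=v\fc$.

At each non-regular $\tau\in(0,\theta)$, join the chambers just before and just after $\tau$ by a minimal gallery. All chambers of this gallery contain $\lambda(\tau)$ in their closures. As $\theta\leq\pi$, a root outside $\Phi_I$ vanishes at most once on $\lambda([0,\theta])$. So these galleries combine to a minimal gallery $\fc_a=v_a\fc$, where $v_a=s_1\cdots s_a$ and $v_m=v$. Let $\beta_a\notin\Phi_I$ be the root that is positive on $\fc_{a-1}$ and negative on $\fc_a$. We have times $0<t_1\leq\dots\leq t_m<\theta$ with
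\[
\beta_a(\lambda(t_a))=0,\qquad\beta_a(\lambda'(t_a))<0,\qquad\beta_a(\lambda(\theta))<0.
\]
Take $\varepsilon>0$ smaller than all gaps between distinct elements of $\{0,t_1,\dots,t_m,\theta\}$ and put $\mu(t)=\lambda(t+\varepsilon)$. We define $\Sigma$ by making the $a$th left move at time $t_a$ and the $b$th right move at time $t_b-\varepsilon$.

\emph{A monotone quantity.} For $\xi\in W$ consider the Wronskian
\[
\omega(\xi)=\langle\lambda'(t),\xi\mu(t)\rangle-\langle\lambda(t),\xi\mu'(t)\rangle.
\]
It does not depend on $t$, since $\lambda''=-\lambda$ and $\mu''=-\mu$. Hence $\omega(\sigma\xi\sigma^{-1})=\omega(\xi)$. Also $\omega$ is constant on $W_I\xi W_I$.

If the path is at $u$ after $a$ left and $b$ right moves of $\Sigma$, put $\xi=v_auv_b^{-1}$. Only folds change $\xi$. Its initial value $\xi_0$ lies in $W_Ixyw_I$ and its final value is $\xi_1=\sigma xw_I\sigma^{-1}$. Therefore $\omega(\xi_0)=\omega(\xi_1)$.

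Suppose the $a$th left move is a fold, made at time $t$ after $b$ right moves. It replaces $\xi$ by $s_{\beta_a}\xi$, and the condition $s_au>u$ says that $\xi^{-1}\beta_a$ is positive on $\fc_b$. As $\mu(t)\in\overline{\fc_b}$ we get
\[
\omega(s_{\beta_a}\xi)-\omega(\xi)=-2\beta_a(\lambda'(t))\,\beta_a(\xi\mu(t))\geq0.
\]
Since $t+\varepsilon$ is regular, equality forces $\xi^{-1}\beta_a\in\Phi_I^+$.

Suppose the $b$th right move is a fold, made at time $t$ after $a$ left moves. It replaces $\xi$ by $\xi s_{\beta_b}$, and the condition $us_b<u$ says that $\xi\beta_b$ is negative on $\fc_a$. As $\lambda(t)\in\overline{\fc_a}$ we get
\[
\omega(\xi s_{\beta_b})-\omega(\xi)=2\beta_b(\mu'(t))\,\beta_b(\xi^{-1}\lambda(t))\geq0.
\]
Since $t$ is regular, equality forces $\xi\beta_b\in\Phi_I$.

As $\omega(\xi_0)=\omega(\xi_1)$, equality holds at every fold of $\Sigma$. In particular right folds preserve the coset $W_I\xi$, and so the vector $\xi^{-1}\lambda$.

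\emph{There are no left folds in $\Sigma$.} Otherwise consider the last one, and put $\gamma=\xi^{-1}\beta_a\in\Phi_I^+$ as above. Then $\xi_1\in W_Is_{\beta_a}\xi$, so
\[
\gamma(\xi_1^{-1}\lambda(\theta))=-\beta_a(\lambda(\theta))>0.
\]
On the other hand $\xi_1^{-1}\lambda(\theta)=\sigma w_Ix^{-1}\lambda(0)$, and every root of $\Phi_I^+$ is $\leq0$ at this point because $x\in W^I$. This is a contradiction.

Hence $\xi_1\in W_I\xi_0$. Since $\sigma$ commutes with $w_I$ this says that $\sigma x\sigma^{-1}\in W_Ixy$. Taking inverses and applying them to $\lambda$ gives $e^{-i\theta}\sigma\kappa=y^{-1}\kappa$, which is (1).

Now suppose $\Phi_I$ vanishes on $\kappa$. Then $x\Phi_I=\Phi_I$, so $x\Phi_I^+=\Phi_I^+$. The element $\sigma x\sigma^{-1}\in W_Ix$ also stabilises $\Phi_I^+$, so it equals $x$ and $x\in\Omega$. Each $\xi$ stabilises $\Phi_I$, so there are no right folds and $\xi_0=\xi_1=w_Ix$. This is the longest element of $W_Ix$, so
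\[
w_Ix>r_lw_Ix>\dots>r_1\cdots r_lw_Ix.
\]
Reading the first $l$ moves backwards, we see that none of them is a fold. So the path starts at $zw_Ix=zxw_I$, and $y=x^{-1}zx$.
\end{proof}

\section{The Brauer Construction}

In this section $G$ is any finite group. Complexes are bounded and finite-dimensional, $X^*$ is the $k$-dual of $X$, and $\simeq$ denotes homotopy equivalence. For perfect complexes $A,A'$ of $kG$-modules we put
\[
h_G(A,A')=\sum_{j\in\mathbb{Z}}\dim_k\Hom_{D^b(kG)}(A,A'[j]).
\]
As $kG$ is a symmetric algebra, $h_G(A,A')=h_G(A',A)$. When $h_G$ is applied to bimodules, only the left action is meant.

\subsection{Splendid Complexes}

We write $X(R)$ for the Brauer construction of a complex $X$ of $p$-permutation modules at a $p$-subgroup $R$, and $\Br_R$ for the Brauer homomorphism. The construction commutes with duality and takes a permutation module to the permutation module on the $R$-fixed points. By a theorem of S. Bouc \cite{Bo} (see also \cite[Appendix]{BDR}), $X$ is contractible if all the $X(R)$ are acyclic.

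Let $H\leq G$. A complex of $(kG,kH)$-bimodules is \emph{splendid} if its terms are summands of sums of bimodules $kG\otimes_{kR}kH$, for $p$-subgroups $R\leq H$. It gives a \emph{Rickard equivalence} between $kGb$ and $kHf$ if $X\otimes_{kH}X^*\simeq kGb$ and $X^*\otimes_{kG}X\simeq kHf$. The same definitions apply over $\cO$. For a homomorphism $\psi$ defined on $Q$ we put $\Delta_\psi Q=\{(\psi(u),u)\mid u\in Q\}$, and we omit $\psi$ when it is an inclusion.

\begin{lem}\label{lem:tensor}
Let $X$ be a splendid complex of $(kG,kH)$-bimodules and $Q\leq H$ a $p$-subgroup. Then $X(\Delta Q)$ is a splendid complex of $(kC_G(Q),kC_H(Q))$-bimodules. For any complex $X'$ of $p$-permutation $(kJ,kG)$-bimodules and any $\psi:Q\to J$,
\[
(X'\otimes_{kG}X)(\Delta_\psi Q)\cong X'(\Delta_\psi Q)\otimes_{kC_G(Q)}X(\Delta Q).
\]
\end{lem}

\begin{proof}
There is a natural map from right to left, so we may assume $X'=k\Xi'$ and $X=k\Xi$ for bisets $\Xi'$ and $\Xi=G\times_RH$. The group $G$ acts freely on $\Xi$. If $\xi\in\Xi$ has image $g$ under the multiplication map $\Xi\to G$, then $g'\xi=\xi u$ implies $g'=gug^{-1}$. So $g\in C_G(Q)$ when $\xi$ is fixed by $\Delta Q$, which gives the first claim. Any point of $\Xi'\times_G\Xi$ has a representative $(\xi',\xi)$ with $g=1$. If the point is fixed by $\Delta_\psi Q$, then $\xi$ is fixed by $\Delta Q$ and $\xi'$ by $\Delta_\psi Q$. By freeness, a representative with these two properties is unique up to $C_G(Q)$.
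\end{proof}

\begin{lem}\label{lem:split}
Let $f$ be a block idempotent of $kH$, and $Q\leq H$ a $p$-subgroup with $C_G(Q)\leq H$ and $\Br_Q(f)\neq0$. Let $X=Xf$ be a splendid complex of $(kG,kH)$-bimodules with $X(\Delta Q)\simeq kC_G(Q)\Br_Q(f)$. Then the unit
\[
\eta:kHf\to\End^\bullet_{kG}(X)=X^*\otimes_{kG}X
\]
is a split injection of complexes of bimodules.
\end{lem}

\begin{proof}
By Lemma \ref{lem:tensor} the source and target of $\eta(\Delta Q)$ both have cohomology $kC_G(Q)\Br_Q(f)$. Following $\eta(\Delta Q)$ by the natural map to $\End^\bullet_{kC_G(Q)}(X(\Delta Q))$ gives the action of this algebra on itself. So $\eta(\Delta Q)$ is injective on cohomology, and hence a quasi-isomorphism.

The source and target of $\eta$ are self-dual, so we can form the bimodule endomorphism $\eta^*\eta$ of $kHf$. It induces an automorphism of $(kHf)(\Delta Q)\neq0$, so it is not nilpotent. As $Z(kHf)$ is local, it is invertible.
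\end{proof}

\subsection{A Criterion for Rickard Equivalence}\label{sec:crit}

Let $b$ be a block idempotent of $kG$ with abelian defect group $D$, and let $(D,c)$ be a maximal $b$-Brauer pair. Put $L=C_G(D)$ and $N=N_G(D,c)$. For $Q\leq D$ let $b_Q$ be the block idempotent of $kC_G(Q)$ with $\Br_D(b_Q)c=c$. Recall that $N/L$ is a $p'$-group and that $N$ controls the fusion of the pairs $(Q,b_Q)$ \cite{AB}. For $n\in N$ we write ${}^nX$ for the twist of a bimodule $X$ by conjugation with $n$ on both sides.

\begin{prop}\label{prop:crit}
Let $X=Xc$ be a splendid complex of $(kG,kL)$-bimodules with $X(\Delta D)\simeq kLc$ and ${}^nX\simeq X$ for all $n\in N$. For $Q\leq D$ consider the inequality
\begin{equation}\tag{$*_Q$}
h_{C_G(Q)}(X(\Delta Q),X(\Delta Q))\leq\dim kC_N(Q)c.
\end{equation}
\begin{enumerate}
\item If $(*_Q)$ holds, then $(1-b_Q)X(\Delta Q)$ is acyclic.
\item If $(*_Q)$ holds for all $Q\leq D$, then a summand of $X$ with acyclic complement extends to a splendid Rickard equivalence between $kGb$ and $kNc$. Moreover Conjecture \ref{con} holds for $b$.
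\end{enumerate}
\end{prop}

\begin{proof}
\emph{Extension to $N$.} Write $X=X_0\oplus X_1$, where $X_0$ is an indecomposable complex with $X_0(\Delta D)\simeq kLc$, and $X_1(\Delta D)\simeq0$. Then $X_0=bX_0$, and ${}^nX_0\cong X_0$ for $n\in N$ by the Krull--Schmidt theorem. So there is a $k$-linear automorphism $\tau$ of the complex $X_0$ with
\[
\tau(gml)={}^ng\,\tau(m)\,{}^nl\qquad(g\in G,\ m\in X_0,\ l\in L).
\]
It acts on $H^0(X_0(\Delta D))=kLc$ by $a\mapsto z\cdot{}^na$ for a central unit $z$. After scaling $\tau$ we may assume that $z-c$ is nilpotent.

The pairs $(n,\tau)$ with these properties form a group $\widehat N$. It maps onto $N$ with kernel $1+J(\End(X_0))$, which is a finite $p$-group. Letting $L$ act on $X_0$ by conjugation embeds $L$ as a normal subgroup of $\widehat N$. By the Schur--Zassenhaus theorem $\widehat N/L\to N/L$ splits. So $\widehat N\to N$ has a section $n\mapsto(n,\tau_n)$ extending the embedding of $L$. Setting $m\cdot n=n\tau_n^{-1}(m)$ makes $X_0$ a complex of $(kG,kN)$-bimodules. It is splendid because $p\nmid|N:L|$.

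\emph{Part (1).} Apply Lemma \ref{lem:split} to $b_QX_0(\Delta Q)$, with the groups $C_N(Q)\leq C_G(Q)$, the block $c$ and the $p$-subgroup $D$. It shows that this summand alone contributes at least $\dim kC_N(Q)c$ to the left side of $(*_Q)$. So its complement in $X(\Delta Q)$ is acyclic. For $Q=1$ this also shows that $X_1$ is acyclic.

\emph{Part (2).} By Lemma \ref{lem:split}, $X_0^*\otimes_{kG}X_0=kNc\oplus\cE$. The terms of $\cE$ are projective on each side and belong to a block of $N\times N$ with normal defect group $D\times D$. So to prove $\cE\simeq0$ it suffices to show that $\cE(\Delta_\psi Q)$ is acyclic for $Q\leq D$ and $\psi:Q\to D$ injective. If $\psi$ is the inclusion this follows from Lemma \ref{lem:tensor} and $(*_Q)$. It therefore holds whenever $\psi$ is induced by an element of $N$.

In general $\cE(\Delta_\psi Q)$ is a summand of $X_0^*(\Delta_\psi Q)\otimes_{kC_G(Q)}X_0(\Delta Q)$. The first factor is zero unless $\psi(u)=g^{-1}ug$ for some $g\in G$. In that case it is a translate of $X_0^*(\Delta\psi(Q))$, and by (1) its cohomology lies in the block ${}^gb_{\psi(Q)}$. So the product is acyclic unless ${}^gb_{\psi(Q)}=b_Q$. But then $\psi$ is induced by an element of $N$, by control of fusion. Hence $\cE\simeq0$.

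Thus $\eta$ and $\eta^*$ are homotopy equivalences. Put $\Pi=X_0\otimes_{kN}X_0^*$. By the triangle identities, the other two adjunction maps $kGb\to\Pi\to kGb$ become homotopy equivalences on applying $-\otimes_{kG}X_0$. Their composite is therefore not nilpotent, and so is invertible. Hence $\Pi=kGb\oplus\Pi'$ with $\Pi'\otimes_{kG}X_0\simeq0$. Now $\Pi'$ is a summand of $\Pi'\otimes_{kG}\Pi\simeq0$, so $X_0$ gives a Rickard equivalence.

Splendid Rickard equivalences lift from $k$ to $\cO$ \cite[Theorem 5.2]{Ri96}. Finally, induction from $N$ to $N_G(D)$ is a splendid Morita equivalence between the block $c$ of $N$ and the Brauer correspondent of $b$.
\end{proof}

\section{The Finite Reductive Groups}

We return to $G=\bG^F$. Let $q>1$ be the real number such that $F$ acts on the cocharacters of any $F$-stable torus as $q$ times a map of finite order.

\subsection{Levi Subgroups}

Throughout, $\zeta=e^{i\theta}$ denotes a root of unity with $0\leq\theta\leq\pi$. For an $F$-stable Levi subgroup $\bK$, let $V_\zeta(\bK)$ be the $q\zeta$-eigenspace of $F$ on $X_*(Z(\bK)^\circ)\otimes\mathbb{C}$. The centraliser in $\bG$ of a set of such vectors is the $F$-stable Levi subgroup containing $\bK$ whose roots are those vanishing on the set. We call $\bK$ \emph{$\zeta$-split} if it is the centraliser of $V_\zeta(\bK)$. When $F$ is a Frobenius endomorphism and $\zeta$ has order $d$, these are the usual $d$-split Levi subgroups.

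We call $\zeta$ \emph{relevant} if the algebraic integer $q\zeta-1$ lies in some prime ideal above $p$. The number of $F$-fixed points of a torus is $|\det(F-1)|$. It is therefore divisible by $p$ exactly when $F$ has an eigenvalue $q\zeta$ with $\zeta$ relevant.

Condition (H) passes to Levi subgroups, and it implies that the centraliser in $\bG$ of a $p$-element is connected and is a Levi subgroup \cite[Chapter 13]{CE}. By induction the same is then true of the centraliser of a finite abelian $p$-subgroup.

\begin{lem}\label{lem:cent}
Assume (H). Let $\bK$ be an $F$-stable Levi subgroup and $Z_K$ the Sylow $p$-subgroup of $Z(\bK)^F$. Then $C_\bG(Z_K)$ is the centraliser of the spaces $V_\zeta(\bK)$ with $\zeta$ relevant.
\end{lem}

\begin{proof}
Let $\bM\supseteq\bK$ be an $F$-stable Levi subgroup. By (H), $Z_K$ is central in $\bM$ if and only if $p\nmid|(Z(\bK)^\circ/Z(\bM)^\circ)^F|$. This holds if and only if $V_\zeta(\bK)=V_\zeta(\bM)$ for all relevant $\zeta$. Each of the two centralisers is the largest $\bM$ with this property.
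\end{proof}

\subsection{Deligne--Lusztig Varieties}

Let $\bP$ be a parabolic subgroup with unipotent radical $\bV$ and an $F$-stable Levi complement $\bK$. The groups $G$ and $K$ act on the left and right of
\[
Y_\bP=\{g\bV\in\bG/\bV\mid g^{-1}F(g)\in\bV F(\bV)\}.
\]
Let $\Gamma(Y_\bP)$ be Rickard's complex of $p$-permutation bimodules representing $R\Gamma_c(Y_\bP,k)$ \cite{Ri94}. It is defined up to homotopy and, like \'etale cohomology, is unchanged by equivariant finite bijective morphisms. We use three facts.

\begin{enumerate}
\item[(DL1)] $\Gamma(Y_\bP)$ can be taken to be splendid. For a $p$-subgroup $Q\leq K$, the complex $\Gamma(Y_\bP)(\Delta Q)$ is homotopy equivalent to that of the variety defined in the same way by $C_\bG(Q)$ and $C_\bV(Q)$ \cite[Sections 2.C and 3.A]{BDR}.
\item[(DL2)] If $\bP'$ is a parabolic subgroup of $\bK$ with an $F$-stable Levi complement, then $Y_{\bP'\bV}\cong Y_\bP\times_KY_{\bP'}$. So $\Gamma(Y_{\bP'\bV})\cong\Gamma(Y_\bP)\otimes_{kK}\Gamma(Y_{\bP'})$ in the derived category \cite[Chapter 7]{CE}.
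\item[(DL3)] The complexes $\Gamma(Y_\bB)$, where $\bB$ runs over the Borel subgroups with an $F$-stable maximal torus, generate the perfect complexes of $kG$-modules as a thick subcategory \cite[Th\'eor\`eme A]{BR}.
\end{enumerate}

Let $\bK$ be $\zeta$-split. Call $\lambda\in V_\zeta(\bK)$ \emph{generic} if $\re\alpha(\lambda)\neq0$ for all roots $\alpha$ outside $\bK$. The roots with $\re\alpha(\lambda)\geq0$ then define a parabolic subgroup $\bP_\lambda$ with Levi complement $\bK$. We put $\Gamma_K^G=\Gamma(Y_{\bP_\lambda})$, with $\zeta$ understood. The cyclic shift in the next proof goes back to \cite{DL,BM,DM}.

\begin{lem}\label{lem:indep}$ $
\begin{enumerate}
\item Up to homotopy, $\Gamma_K^G$ does not depend on the generic vector $\lambda\in V_\zeta(\bK)$. So it is invariant under automorphisms of $\bG$ that commute with $F$ and stabilise $\bK$.
\item If $\bK'$ is $\zeta$-split in $\bK$, then it is $\zeta$-split in $\bG$, and $\Gamma_{K'}^G\cong\Gamma_K^G\otimes_{kK}\Gamma_{K'}^K$ in the derived category.
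\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\zeta=1$ then $\bP_\lambda$ is $F$-stable and $\Gamma_K^G$ is the bimodule of Harish-Chandra induction. This is independent of the parabolic subgroup by \cite{HL}.

Let $\theta>0$, and take any $\lambda\in V_\zeta(\bK)$ with centraliser $\bK$. We consider only times $t$ for which $e^{it}\lambda$ is generic; this excludes a discrete set. Let $\bV_t$ and $Y_t$ be the corresponding unipotent radical and variety, so that $F(\bV_t)=\bV_{t+\theta}$. For $a=g\bV_t$ and $a'=g'\bV_{t'}$, write $a\sim a'$ if $g^{-1}g'\in\bV_t\bV_{t'}$. Thus $Y_t=\{a\mid a\sim F(a)\}$.

If $t\leq t'\leq t''\leq t+\pi$, then looking at roots gives
\[
\bV_{t'}=(\bV_{t'}\cap\bV_t)(\bV_{t'}\cap\bV_{t''}),\qquad\bV_t\cap\bV_{t''}\subseteq\bV_{t'}.
\]
So the triples $a\sim a'\sim a''$ and the pairs $a\sim a''$ both form the homogeneous space $\bG/(\bV_t\cap\bV_{t''})$, and forgetting $a'$ is an isomorphism.

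For $t\leq t'\leq t+\theta$ and $a\in Y_t$, let $a'\in\bG/\bV_{t'}$ be defined by $a\sim a'\sim F(a)$. Then $a'\sim F(a)\sim F(a')$, so $a'\in Y_{t'}$. We obtain $G\times K$-equivariant morphisms
\[
Y_t\to Y_{t'}\to Y_{t+\theta}\to Y_{t'+\theta}
\]
in which any two consecutive maps compose to $F$. So the first map is finite and bijective. Hence the homotopy class of $\Gamma(Y_t)$ depends only on $\lambda$. It is locally constant in $\lambda$, and $\lambda$ ranges over the complement of finitely many complex hyperplanes, which is connected.

(2) Let $\lambda'$ be generic for $\bK'$ in $\bK$. For small $\varepsilon>0$ the vector $\lambda+\varepsilon\lambda'$ is generic for $\bK'$ in $\bG$, and we apply (DL2).
\end{proof}

\section{Sheaves on Bruhat Cells}

Fix an $F$-stable maximal torus $\bT$ in an $F$-stable Borel subgroup $\bB=\bT\bU$. Let $W$ be the Weyl group and choose representatives $\dot w$ of its elements. Sheaves are \'etale sheaves of $k$-vector spaces and all functors are derived. Equivariant complexes are complexes on quotient stacks \cite{LO}.

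If a connected unipotent group $\bV$ acts on a variety, the $\bV$-equivariant complexes form a full subcategory of all complexes. The inclusion has a left adjoint $\Av_!^\bV$ and a right adjoint $\Av_*^\bV$. Up to shift these send $\cF$ to the two direct images of $k\boxtimes\cF$ under the action map.

\subsection{Averaging}

A \emph{Kummer sheaf} on a torus is a local system of rank one that is trivialised by a separable power map. For $u\in W$ and a Kummer sheaf $\chi$ on $\bT$, let $\cS_{u,\chi}$ be the extension by zero to $\bG$ of the pullback of $\chi$ along $\bU\dot u\bT\bU\to\bT$. Let $\cH\subseteq D^b_c(\bG)$ be the triangulated subcategory that these generate.

For $\cF\in\cH$ let $m_u(\cF)$ be the total dimension of the cohomology of the stalk at $\dot u$. Filtering by cells shows that $\cF$ is an iterated extension of shifts of the $\cS_{u,\chi}$ in which the index $u$ occurs exactly $m_u(\cF)$ times.

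On $\bU\times\bU$-equivariant complexes we define, by translating and then averaging,
\[
\sL_w\cF=\Av_!^{\bU\times1}(\dot w\cF),\qquad\sR_w\cF=\Av_!^{1\times\bU}(\cF\dot w).
\]
These are convolutions with the constant sheaf on $\bU\dot w\bU$. In formulas we ignore shifts and translations by $\bT$, which do not affect the numbers $m_u$. The $\sL$'s commute with the $\sR$'s, and $\sL_{ww'}=\sL_w\sL_{w'}$ and $\sR_{ww'}=\sR_{w'}\sR_w$ when lengths add. By proper base change,
\begin{equation}\label{eq:stalk}
m_1(\sR_{u^{-1}}\cF)=m_u(\cF).
\end{equation}
The next lemma is well known, compare \cite{BBM}. We include a proof for our coefficients.

\begin{lem}\label{lem:hecke}
The functors $\sL_w$ and $\sR_w$ are autoequivalences of $\cH$. For a simple reflection $s$ and $\cF\in\cH$,
\[
m_u(\sL_s^{-1}\cF)\leq m_{su}(\cF)+2m_u(\cF),\qquad m_u(\sR_s\cF)\leq m_{us}(\cF)+2m_u(\cF).
\]
The last term can be omitted from the first inequality if $su<u$, and from the second if $us>u$.
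\end{lem}

\begin{proof}
By symmetry it is enough to study $\sL=\sL_s$ and its right adjoint $\sL'=\Av_*^{\bU\times1}(\dot s^{-1}\,\cdot\,)$. Let $\bP_s=\bB\cup\bB s\bB$, and let $j$ be the inclusion of $\bB s\bB\times^\bB\bG\cong\mathbb{A}^1\times\bG$ in $\bP_s\times^\bB\bG$. Then $\sL\cF$ and $\sL'\cF$ are the direct images of $j_!(k\boxtimes\cF)$ and $j_*(k\boxtimes\cF)$ under the multiplication map to $\bG$, which is a $\mathbb{P}^1$-bundle.

Suppose $\cF$ is one of the $\cS_{u,\chi}$. Then $\cF$ is left $\bB$-equivariant against a Kummer sheaf. So in the chart around the boundary given by the negative root subgroup, $k\boxtimes\cF$ has the form $\cL\boxtimes\cF$ for a Kummer sheaf $\cL$ on $\mathbb{G}_m$. By the K\"unneth formula its $*$-extension there is $(\iota_*\cL)\boxtimes\cF$, where $\iota:\mathbb{G}_m\to\mathbb{A}^1$. All the stalks below can therefore be computed on the fibres $\mathbb{P}^1$.

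Fix $u<su$ and $\cS=\cS_{u,\chi}$. The map $\bP_s\times^\bB\bB u\bB\to\bP_su\bB$ is an isomorphism. So on $\bP_su\bB$ the complexes $\sL\cS$ and $\sL'\cS$ are the $!$- and $*$-extensions of a local system of rank one on $\bB su\bB$, and they vanish elsewhere. We find the following values, all other stalks being zero:
\[
\begin{array}{c|ccccc}
&\sL\cS&\sL'\cS&\sL\sL\cS&\sL'\sL\cS&\sL\sL'\cS\\\hline
m_u&0&\leq2&1&1&1\\
m_{su}&1&1&\leq2&0&0
\end{array}
\]
Indeed, in the last three columns the stalk at $\dot u$ is $R\Gamma_c(\mathbb{A}^1,k)$. The stalks at $\dot s\dot u$ are respectively $R\Gamma_c(\mathbb{G}_m,\cL)$, $R\Gamma(\mathbb{A}^1,\iota_!\cL)=0$ and $R\Gamma_c(\mathbb{A}^1,\iota_*\cL)=0$, for Kummer sheaves $\cL$.

All five complexes are left $\bU$-equivariant and right $\bB$-equivariant against $\chi$. So they lie in $\cH$, and the last two are shifts of $\cS$. These shifts are zero by adjunction, because $\cS$, $\sL\cS$ and $\sL'\cS$ all have graded endomorphism algebra $H^*(\bT,k)$. The unit and counit at $\cS$ are non-zero, so they are isomorphisms. By the triangle identities so are the unit at $\sL'\cS$ and the counit at $\sL\cS$.

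As $u$ and $\chi$ vary, the objects $\cS,\sL\cS$ generate $\cH$, and so do the objects $\cS,\sL'\cS$. Hence $\sL$ and $\sL'$ are inverse autoequivalences of $\cH$. The inequalities follow from the table by filtering $\cF$.
\end{proof}

\subsection{An Upper Bound}\label{sec:bound}

Let $\bP_I=\bL_I\bU_I$ be a standard parabolic subgroup. Let $\dot v\in N_\bG(\bT)$ be such that $F'=\operatorname{ad}(\dot v)\circ F$ stabilises $\bL_I$ and $\bB\cap\bL_I$, and put $K=\bL_I^{F'}$. Let $\Gamma$ be the complex of $(kG,kK)$-bimodules attached to
\[
Y=\{g\bU_I\mid g^{-1}F(g)\in\bU_I\dot vF(\bU_I)\}.
\]
For $w\in W$ let $\Gamma_w$ be the complex of $kG$-modules obtained by taking $(\emptyset,\dot w)$ in place of $(I,\dot v)$. For $y\in W_I$ let $\Gamma'_y$ be the complex of $kK$-modules defined in the same way from $(\bL_I,F')$.

\begin{prop}\label{prop:bound}
Let $A$ be a perfect complex of $kK$-modules. There are objects $\cM_x\in\cH$, for $x\in W^I$, such that $m_u(\cM_x)=0$ for $u\notin xW_I$ and
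\begin{align*}
m_{xyw_I}(\cM_x)&=h_K(A,\Gamma'_y)&&(y\in W_I),\\
h_G(\Gamma\otimes_{kK}A,\Gamma_w)&\leq\sum_{x\in W^I}m_{F(xw_I)}(\sL_w^{-1}\sR_v\cM_x)&&(w\in W).
\end{align*}
\end{prop}

\begin{proof}
\emph{The sheaves.} The variety $Y$ is a $K$-torsor over a locally closed subvariety of $\bG/\bP_I$, so $A$ defines a complex of local systems there. Its extension by zero is a $G$-equivariant complex $\cA$ on $\bG/\bP_I$ with cohomology complex $\Gamma\otimes_{kK}A$.

Let $\cL_A$ be the complex on $\bL_I$ defined by $A$ and the Lang covering $l\mapsto lF'(l)^{-1}$. Let $\cK$ be the extension by zero to $\bG$ of the pullback of $\cL_A$ along $\bU_I\bL_I\dot vF(\bU_I)\to\bL_I$. By the definition of $Y$, the pullback of $\cA$ to $\bG$ is the pullback of $\cK$ along $g\mapsto g^{-1}F(g)$.

In the same way $(\emptyset,\dot w)$ and the regular representation of $\bT^{wF}$ give $\cA_w$ on $\bG/\bB$, with cohomology complex $\Gamma_w$, and $\cK_w$ on $\bG$.

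\emph{The filtration.} As $\bG/\bB$ is proper, adjunction and base change give
\[
\RHom_{kG}(\Gamma\otimes_{kK}A,\Gamma_w)=\RHom_{[G\backslash(\bG/\bP_I\times\bG/\bB)]}(\mathrm{pr}_1^*\cA,\mathrm{pr}_2^!\cA_w).
\]
We filter by the $\bG$-orbits on the product. They are indexed by $x\in W^I$, the orbit of $(\dot x\bP_I,\bB)$ being $\bG/\mathbf{H}_x$ with $\mathbf{H}_x=\bB\cap{}^x\bP_I$. The contribution of an orbit is the $\RHom$ from the $*$-pullback of $\cA$ to the $!$-pullback of $\cA_w$. The orbit is smooth over $\bG/\bB$, so this $!$-pullback is a shift of the $*$-pullback.

The Lang map identifies $[G\backslash\bG/\mathbf{H}_x]$ with the quotient of $\bG$ by the action $g\mapsto hgF(h)^{-1}$ of $\mathbf{H}_x$. Since $\mathbf{H}_x$ is the semidirect product of $\bT$ and a connected unipotent group, we may replace $\mathbf{H}_x$ by $\bT$. Up to shift the contribution is therefore
\[
\RHom_\bT(\dot x\cK F(\dot x)^{-1},\cK_w)=\RHom_\bT(\cF_x,\cK_w),\qquad\cF_x=\Av_!^{\bU\times\bU}(\dot x\cK F(\dot x)^{-1}).
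\]

\emph{The complex $\cF_x$.} Put $\cM=\Av_!^{\bU\times\bU}\cL_A$. This is equivariant for $F'$-twisted conjugation by $\bT$, which is transitive on each $\bT\dot y$ with finite abelian stabiliser. So its cohomology sheaves on each cell are extensions of Kummer sheaves, and $\cM\in\cH$.

Let $\bU'=\bU\cap\bL_I$. The complex $\cK$ is the average of $\cL_A\dot v$ under $\bU_I\times F(\bU_I)$. Also $\cM=\Av_!^{\bU\times\bU'}\cL_A$ and $\dot v^{-1}\bU'\dot v\subseteq\bU$. Hence
\[
\Av_!^{\bU'\times F(\bU')}\cK=\Av_!^{\bU\times\bU}(\cL_A\dot v)=\sR_v\cM.
\]
As ${}^x\bU'\subseteq\bU$, we may replace $\cK$ by this average in the definition of $\cF_x$. So $\cF_x=\sL_x\sR_{F(x)^{-1}}\sR_v\cM$.

\emph{The dimension of a contribution.} The functors $\sL_w$, $\sR_w$ and their right adjoints lift to $\bT$-equivariant complexes, the action of $\bT$ being transported by $\dot w$. Forgetting equivariance detects isomorphisms, so by Lemma \ref{lem:hecke} the lifts are equivalences on the objects lying over $\cH$.

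Both $\sL_w^{-1}\cK_w$ and $\sR_w^{-1}\cK_w$ are shifts of sheaves on the closed cell $\bB$. This cell is homogeneous under $\bT\ltimes(\bU\times\bU)$, the stabiliser of $1$ has component group $\bT^{wF}$, and both sheaves correspond to its regular representation. So $\RHom_\bT$ into either of them is the dual of the stalk at $1$. Hence the contribution of $x$ has total dimension
\begin{equation}\label{eq:dim}
m_1(\sL_w^{-1}\cF_x)=m_1(\sR_w^{-1}\cF_x).
\end{equation}

Apply this first to $(\bL_I,F')$ with its improper parabolic subgroup, where there is only one orbit. Inflation from $\bL_I$ to $\bP_I$ preserves stalks and commutes with $\sR_y$ for $y\in W_I$. We get $h_K(A,\Gamma'_y)=m_1(\sR_y^{-1}\cM)$. Put $\cM'=\sR_{w_I}^{-1}\cM$, which is supported on $\bP_I$. Since $\sR_{w_I}=\sR_y\sR_{w_Iy^{-1}}$, equation (\ref{eq:stalk}) gives
\[
h_K(A,\Gamma'_y)=m_1(\sR_{w_Iy^{-1}}\cM')=m_{yw_I}(\cM').
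\]
Lengths add in $W^I\cdot W_I$, so $\cM_x=\sL_x\cM'$ has the stated stalks.

Finally, lengths add on both sides of $w_Iv=vF(w_I)$, and also in $F(w_I)F(x)^{-1}$. So $\cF_x=\sR_{F(xw_I)^{-1}}\sR_v\cM_x$. By (\ref{eq:stalk}) and (\ref{eq:dim}), the contribution of $x$ has total dimension $m_{F(xw_I)}(\sL_w^{-1}\sR_v\cM_x)$.
\end{proof}

\section{Deligne--Lusztig Induction of Cuspidal Complexes}

A perfect complex $A$ of $kG$-modules is \emph{$\zeta$-cuspidal} if $h_G(A,\Gamma_K^G)=0$ for all proper $\zeta$-split Levi subgroups $\bK$. Then also $h_G(A,\Gamma_K^G\otimes_{kK}A')=0$ for all perfect $A'$. The $\zeta$-cuspidal complexes form a thick subcategory. Note that the definition asks for vanishing in every degree, not just of an Euler characteristic.

\subsection{A Mackey Formula}

\begin{thm}\label{thm:mackey}
Let $\bK$ be $\zeta$-split and put $\Gamma=\Gamma_K^G$. Let $f$ be a block idempotent of $kK$ with a defect group $Q$ such that $C_\bG(Q)\subseteq\bK$. Let $A$ be a $\zeta$-cuspidal perfect complex of $kKf$-modules.
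\begin{enumerate}
\item For every perfect complex $A'$ of $kK$-modules,
\[
h_G(\Gamma\otimes_{kK}A,\Gamma\otimes_{kK}A')=\sum_{n\in N_G(\bK)/K}h_K(A,{}^nA').
\]
\item If $b$ is a central idempotent of $kG$ with $\Br_Q(b)=0$, then $b\Gamma\otimes_{kK}A$ is acyclic.
\end{enumerate}
\end{thm}

We first prove one inequality on a set of generators.

\begin{lem}\label{lem:upper}
The left side of (1) is at most the right side when $A'$ is one of the generators given by (DL3) for $\bK$.
\end{lem}

\begin{proof}
Choose a generic $\lambda$, and an $F$-stable Borel subgroup of $\bK$ with an $F$-stable maximal torus. The product of this Borel subgroup with the unipotent radical of $\bP_\lambda$ is a Borel subgroup of $\bG$. Conjugating it and the torus to $\bB$ and $\bT$ identifies $(\bK,\bP_\lambda,F)$ with a triple $(\bL_I,\bP_I,F')$ as in section \ref{sec:bound}.

Write $F=q\phi$ on $E=X_*(\bT)\otimes\mathbb{R}$ and choose an inner product invariant under $W$ and $\phi$. We are then in the situation of section \ref{sec:comb}. By Lang's theorem $N_G(\bK)/K$ is identified with $\Omega$, and twisting by $x\in\Omega$ takes $\Gamma'_y$ to $\Gamma'_{xyx^{-1}}$.

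We have $A'=\Gamma'_z$ for some $z\in W_I$, and $\Gamma\otimes_{kK}A'\cong\Gamma_{zv}$ by (DL2). Apply Proposition \ref{prop:bound} with $w=zv$. Factor $\sL_{zv}^{-1}\sR_v$ into functors $\sL_s^{-1}$ and $\sR_s$, applied in the order of the moves in Proposition \ref{prop:paths}. Repeated use of Lemma \ref{lem:hecke} gives
\[
h_G(\Gamma\otimes_{kK}A,\Gamma_{zv})\leq\sum_{x\in W^I}\sum_{y\in W_I}\sum_{\text{paths}}2^{\text{number of folds}}\,h_K(A,\Gamma'_y),
\]
where the paths go from $xyw_I$ to $F(xw_I)$.

Suppose such a path exists, and put $\kappa=x^{-1}\lambda$. By Proposition \ref{prop:paths}(1), $\kappa$ is a $q\zeta$-eigenvector for the maximal torus of $\bK$ of type $y$. So its centraliser $\bK'$ in $\bK$ is $\zeta$-split. A root vanishing on $\re\kappa$ lies in $x^{-1}\Phi_I$ and so vanishes on $\kappa$. Thus $\kappa$ is generic. Moreover $\Phi_I^+$ is non-negative on $\re\kappa$, as $x\in W^I$. So the Borel subgroup defining $\Gamma'_y$ lies in the parabolic subgroup of $\bK$ defined by $\kappa$. By (DL2), $\Gamma'_y\cong\Gamma_{K'}^K\otimes_{kK'}A''$ with $A''$ perfect.

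If $\bK'\neq\bK$, the term therefore vanishes because $A$ is $\zeta$-cuspidal. If $\bK'=\bK$, Proposition \ref{prop:paths}(2) shows that $x\in\Omega$, that $y=x^{-1}zx$, and that the path is the unique one without folds. So the sum is at most $\sum_{x\in\Omega}h_K(A,\Gamma'_{x^{-1}zx})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mackey}]
Let $b$ be as in (2); for (1) we may take $b=0$. By (DL1), $\Gamma(\Delta Q)\simeq kC_G(Q)$. Lemma \ref{lem:split} applied to $(1-b)\Gamma f$ shows that $fkK$ is a summand of $f\Gamma^*\otimes_{kG}(1-b)\Gamma$. By Lemma \ref{lem:indep}(1), $\Gamma\otimes_{kK}kKn\simeq\Gamma$ for $n\in N_G(\bK)$. So each indecomposable bimodule $fkKn$ is also a summand, up to homotopy.

These bimodules are non-isomorphic for distinct cosets $Kn$. Indeed $fkKn$ has vertex $\{(u,n^{-1}un)\mid u\in Q\}$, and if this is $K\times K$-conjugate to $\Delta Q$ then $n\in C_G(Q)K=K$. The Krull--Schmidt theorem now gives
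\[
f\Gamma^*\otimes_{kG}\Gamma\simeq\bigoplus_{n\in N_G(\bK)/K}fkKn\ \oplus\ \cE,
\]
where $\cE$ has $f\Gamma^*\otimes_{kG}b\Gamma$ as a summand.

By adjunction, the left side of (1) exceeds the right side by $h_K(A,\cE\otimes_{kK}A')$. By Lemma \ref{lem:upper} this vanishes on the generators of (DL3), and hence for all perfect $A'$. This proves (1). Taking $A'=A$ gives $h_G(b\Gamma\otimes_{kK}A,b\Gamma\otimes_{kK}A)=0$, which proves (2).
\end{proof}

\subsection{Cuspidal Blocks}

\begin{prop}\label{prop:cusp}
Assume (H) and let $\zeta$ be relevant. Let $b$ be a block idempotent of $kG$ with defect group $P$. If no proper $\zeta$-split Levi subgroup contains $C_\bG(P)$, then $kGb$ is $\zeta$-cuspidal.
\end{prop}

\begin{proof}
Suppose not. Choose a proper $\zeta$-split Levi subgroup $\bK$ that is minimal subject to $h_G(\Gamma,kGb)\neq0$, where $\Gamma=\Gamma_K^G$. Then $A=f\Gamma^*b$ is not acyclic for some block idempotent $f$ of $kK$. It is a perfect complex of $kKf$-modules. If $\bK'$ is a proper $\zeta$-split Levi subgroup of $\bK$, then Lemma \ref{lem:indep}(2) and minimality give
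\[
h_K(\Gamma_{K'}^K,\Gamma^*b)=h_G(\Gamma_{K'}^G,kGb)=0.
\]
So $A$ is $\zeta$-cuspidal.

A defect group $Q$ of $f$ contains $Z_K$, so $C_\bG(Q)\subseteq\bK$ by Lemma \ref{lem:cent}. By the hypothesis on $P$, no $G$-conjugate of $Q$ lies in $P$. Hence $\Br_Q(b)=0$, and $b\Gamma\otimes_{kK}A$ is acyclic by Theorem \ref{thm:mackey}(2). But
\[
h_G(\Gamma\otimes_{kK}A,kGb)=h_K(A,\Gamma^*b)=h_K(A,A)\neq0,
\]
a contradiction.
\end{proof}

\section{Main Theorem}

Let $b$ be a block idempotent of $kG$ with abelian defect group $D$, and keep the notation $c$, $L$, $N$ of section \ref{sec:crit}. Put $\bL=C_\bG(D)$. The proof uses only the following three conditions.

\begin{enumerate}
\item[(a)] $C_\bG(Q)$ is a Levi subgroup for every $Q\leq D$.
\item[(b)] $\bL$ is the centraliser of the spaces $V_\zeta(\bL)$ with $\zeta$ relevant.
\item[(c)] Let $\bK\supseteq\bL$ be an $F$-stable Levi subgroup, and let $\zeta$ be relevant with $V_\zeta(\bK)=V_\zeta(\bL)$. Then every block of $kK$ with defect group $D$ is $\zeta$-cuspidal.
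\end{enumerate}

\subsection{The Equivalence}

\begin{thm}\label{thm:main}
If (a), (b) and (c) hold, then so does Conjecture \ref{con} for $b$. More precisely, there are a parabolic subgroup $\bP$ with Levi complement $\bL$ and a splendid Rickard equivalence between $kGb$ and $kNc$ whose restriction to $G\times L$ is quasi-isomorphic to $R\Gamma_c(Y_\bP,k)c$.
\end{thm}

Let $\zeta_1,\dots,\zeta_r$ be the relevant roots of unity with $V_{\zeta_j}(\bL)\neq0$. Choose $\lambda_j\in V_{\zeta_j}(\bL)$ such that every root vanishing on $\re\lambda_j$ vanishes on all of $V_{\zeta_j}(\bL)$. For an $F$-stable Levi subgroup $\bM\supseteq\bL$ let $\bM_j$ be the centraliser of $\lambda_1,\dots,\lambda_j$ in $\bM$. Then $\bM_0=\bM$, and $\bM_r=\bL$ by (b). Also $\bM_j$ is $\zeta_j$-split in $\bM_{j-1}$, with generic vector $\lambda_j$. We define the splendid complex
\[
X_\bM=\Gamma^{M_0}_{M_1}\otimes_{kM_1}\dots\otimes_{kM_{r-1}}\Gamma^{M_{r-1}}_{M_r}\otimes_{kL}kLc,
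\]
where the $j$th factor is formed with $\zeta_j$.

\begin{lem}\label{lem:chain}
Let $\bM\supseteq\bL$ be an $F$-stable Levi subgroup.
\begin{enumerate}
\item $X_\bM(\Delta Q)\simeq X_{C_\bM(Q)}$ for $Q\leq D$. In particular $X_\bM(\Delta D)\simeq kLc$.
\item If $n\in N$ normalises $\bM$, then it normalises each $\bM_j$ and ${}^nX_\bM\simeq X_\bM$.
\item $h_M(X_\bM,X_\bM)=\dim k(N\cap M)c$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (a), (DL1) and Lemma \ref{lem:tensor}. Part (2) follows from Lemma \ref{lem:indep}(1), since $N$ stabilises each $V_{\zeta_j}(\bL)$.

We prove (3) by induction on $\dim\bM$, the case $\bM=\bL$ being clear. Let $j$ be the first index with $\bK=\bM_j\neq\bM$. Then $X_\bM=\Gamma_K^M\otimes_{kK}X_\bK$ and $V_{\zeta_j}(\bK)=V_{\zeta_j}(\bL)$.

Let $f$ be the block idempotent of $kK$ with $\Br_D(f)c=c$. The block $c$ has defect group $D$ and $(N\cap K)/L$ is a $p'$-group, so $(D,c)$ is a maximal $f$-Brauer pair. By (1), (2) and induction, Proposition \ref{prop:crit}(1) applies to $X_\bK$ with $Q=1$. So $X_\bK$ is quasi-isomorphic to $fX_\bK$, which is $\zeta_j$-cuspidal by (c). As $C_\bM(D)=\bL\subseteq\bK$, Theorem \ref{thm:mackey}(1) gives
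\[
h_M(X_\bM,X_\bM)=\sum_{n\in N_M(\bK)/K}h_K(X_\bK,{}^nX_\bK).
\]
Only the $n$ fixing $f$ contribute. Maximal $f$-Brauer pairs are $K$-conjugate, so these $n$ form the group $(N\cap M)K$. By (2) and induction the sum is
\[
|N\cap M:N\cap K|\cdot\dim k(N\cap K)c=\dim k(N\cap M)c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:chain} to $\bG$ and to the groups $C_\bG(Q)$ with $Q\leq D$. It shows that $X_\bG$ satisfies the hypotheses of Proposition \ref{prop:crit}(2). By (DL2), $X_\bG$ is quasi-isomorphic to $R\Gamma_c(Y_\bP,k)c$ for some parabolic subgroup $\bP$ with Levi complement $\bL$.
\end{proof}

\begin{lem}\label{lem:H}
Condition (H) implies (a), (b) and (c).
\end{lem}

\begin{proof}
We have already noted (a). Since $D\leq Z_L$ we have $C_\bG(Z_L)=\bL$, so (b) is Lemma \ref{lem:cent}. For (c), let $\bK'$ be a $\zeta$-split Levi subgroup of $\bK$ containing $C_\bK(D)=\bL$. Then $V_\zeta(\bK')\subseteq V_\zeta(\bL)=V_\zeta(\bK)$, so $\bK'=\bK$. Now apply Proposition \ref{prop:cusp} to $\bK$.
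\end{proof}

\subsection{\texorpdfstring{$SL_n(q)$ and $SU_n(q)$}{SL and SU}}

\begin{lem}\label{lem:SL}
If $\bG=SL_n$ and $D$ is not cyclic, then (a), (b) and (c) hold.
\end{lem}

\begin{proof}
The group $\widetilde\bG=GL_n$ satisfies (H). Write $\widetilde G=GL_n(\epsilon q)$ with $\epsilon=\pm1$, where $GL_n(-q)$ means $U_n(q)$. For a Levi subgroup $\bK$ of $\bG$ put $\widetilde\bK=\bK Z(\widetilde\bG)$, so that $V_\zeta(\widetilde\bK)=V_\zeta(\bK)\oplus V_\zeta(\widetilde\bG)$. The proofs of (a) and (b) in Lemma \ref{lem:H} work for any abelian $p$-subgroup of $\widetilde G$. So (a) and (b) follow on intersecting with $\bG$.

Let $\bK$ and $\zeta$ be as in (c), and let $f$ be a block idempotent of $kK$ with defect group $D$. Any block $\widetilde f$ of $\widetilde K$ covering $f$ has a defect group $\widetilde D$ with $\widetilde D\cap G=D$. We claim that $C_{\widetilde\bG}(\widetilde D)=\widetilde\bL$. If $p\nmid q-\epsilon$ then $\widetilde D=D$ and this is clear.

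Let $p\mid q-\epsilon$. Then $\widetilde D$ is a Sylow $p$-subgroup of the centraliser in $\widetilde K$ of a semisimple $p'$-element \cite{FS,Br86}. This centraliser is a product of groups $GL_m((\epsilon q)^a)$. Each $m$ is less than $p$, since otherwise $SL_m((\epsilon q)^a)\leq G$ has non-abelian Sylow $p$-subgroups. So $\widetilde D=D_1\times\dots\times D_t$, where each $D_j$ is cyclic and the determinant maps $D_j$ onto $\det\widetilde D$. Each character of $\widetilde D$ occurring in the natural module is faithful on one factor and trivial on the others.

Suppose two distinct such characters agree on $D$. Their quotient is a non-trivial character of $\det\widetilde D$, so it is non-trivial on every $D_j$. Hence either $t=1$, or $t=2$ and the two characters belong to different factors. In the second case the determinant is injective on $D_1$, so $D$ embeds in $D_2$. In both cases $D$ is cyclic, contrary to assumption. So $D$ and $\widetilde D$ have the same eigenspaces, which proves the claim.

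As in Lemma \ref{lem:H}, Proposition \ref{prop:cusp} now shows that $k\widetilde K\widetilde f$ is $\zeta$-cuspidal. Let $\bK'$ be a proper $\zeta$-split Levi subgroup of $\bK$. As a complex of left modules, $\Gamma_{\widetilde K'}^{\widetilde K}$ is induced from $\Gamma_{K'}^K$, since the same is true of the varieties. Its summand induced from $f\Gamma_{K'}^K$ lies in blocks covering $f$, and so is acyclic. Hence $f\Gamma_{K'}^K$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Case (1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:H}. In case (2), $G$ is a direct product of groups of fixed points of simple simply connected groups. Tensor products of splendid Rickard equivalences are again such equivalences, so we may assume $\bG$ is simple. Outside type $A$ every good prime satisfies (H). In type $A$ we use Lemma \ref{lem:SL} and Theorem \ref{thm:main} if $D$ is not cyclic. For cyclic $D$ the conjecture is a theorem of R. Rouquier \cite{Ro98}.
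\end{proof}

\section{Application to the Finite Classical Groups}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
For $GL_n(q)$ and $U_n(q)$ condition (H) always holds, and $SL_n(q)$ and $SU_n(q)$ are covered by Theorem \ref{thm:intro}(2). For the other groups (H) holds for all odd $p$. It remains to treat these when $p=2$, so that $q$ is odd.

Our block lies in the Lusztig series of a semisimple element $s\in G^*$ of odd order. The primes dividing the order of $s$ satisfy (H) for $\bG^*$, so $C_{\bG^*}(s)$ is a Levi subgroup. Let $\bM\leq\bG$ be dual to it. By \cite[Theorem 1.1]{BDR} our block is splendidly Rickard equivalent to a block of $\cO M$ in the series of $s$, with the same defect group $D$ and the same fusion. This block of $\cO M$ is the twist of a unipotent block by a linear character. A group with only classical components has no unipotent $2$-block other than the principal one \cite[Theorem 21.14]{CE}. So $D$ is a Sylow $2$-subgroup of $M$.

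We claim that $\bM$ is a torus. Let $\bM_{sc}\to[\bM,\bM]$ be the simply connected covering, with kernel $Z'\leq Z=Z(\bM_{sc})$. Each direct factor of $\bM_{sc}^F$ is a classical group in odd characteristic whose Sylow $2$-subgroups are abelian modulo the centre. So it is $SL_2(q^a)$ with $q^a\equiv\pm3\pmod8$, and $a$ is odd. Hence $F$ acts with odd order on the $2$-group $Z$. These factors have quaternion Sylow $2$-subgroups, so $Z^F\leq Z'$, and therefore $(Z/Z')^F=1$. It follows that $[\bM,\bM]^F$ is isomorphic to the product of the groups $PGL_2(q^a)$. These have non-abelian Sylow $2$-subgroups, so the product is empty and the claim follows.

So the block of $\cO M$ is isomorphic to $\cO D$ and the inertial quotient is trivial. The Brauer correspondent of our block then also has source algebra $\cO D$, and composing the two equivalences completes the proof.
\end{proof}

\begin{rem}
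In the setting of \cite{Li}, it is shown in \cite[Section 10]{Li} that the Brauer correspondent of any unipotent block of weight $w<p$ is derived equivalent to the corresponding principal block in the main theorem of that paper. By Corollary \ref{cor:intro}, every unipotent block of weight $w$, degenerate or not, is therefore derived equivalent to that principal block.
\end{rem}

\begin{rem}
Theorem \ref{thm:intro} does not cover the bad primes of the exceptional groups, nor groups such as $PGL_n$ with $p\mid n$, which fail (H) and are not simply connected. In those cases the centraliser of an abelian $p$-subgroup need not be a Levi subgroup.
\end{rem}

\end{document}
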